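\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\rd}{{\rm d}}
\newcommand{\bE}{{\bf E}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cF}{{\cal F}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Av}{Av}

\title{The bimodal law of transmission eigenvalues\\
for the Anderson model in the scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We place a block of the Anderson model, with a Gaussian potential of strength
$\lambda$, between two perfect leads in dimension $d\ge2$. Its length satisfies
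$\lambda^{-2}\ll L\le\lambda^{-2-\kappa}$ with $\kappa<1/20$. We prove that, as
$\lambda\to0$, the transmission eigenvalues of a typical sample follow
Dorokhov's bimodal density, proportional to $1/(T\sqrt{1-T})$. In particular,
the sample has almost perfectly transmitting channels although it is opaque on
average, and its Fano factor tends to $1/3$. We also determine the mean
intensity of the eigenchannels inside the sample, as an explicit function of
the depth and of the transmission eigenvalue.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\Lambda=\{1,\dots,L\}\times(\bZ/W\bZ)^{d-1}$ be a piece of
the cylinder $\bZ\times(\bZ/W\bZ)^{d-1}$. We study stationary scattering for
the Anderson Hamiltonian
\begin{equation}\label{H}
 H=H_0+V,\qquad (H_0\psi)(x)=-\sum_{|y-x|=1}\psi(y),
\end{equation}
on this cylinder. The values $V_x$, $x\in\Lambda$, are independent centered
Gaussian variables of variance $\lambda^2$, and $V=0$ outside $\Lambda$. At a
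fixed energy, the transmission matrix $t$ maps the wave incident from the left
to the wave emitted to the right. The eigenvalues $T_i\in[0,1]$ of $t^*t$ are
the \emph{transmission eigenvalues}, and the corresponding scattering states are
the \emph{eigenchannels}. The sum $\sum T_i$ is the conductance, and
$\sum T_i(1-T_i)$ is the shot noise power.

The mean free path is of order $\lambda^{-2}$. For $\lambda^2L\gg1$ the average
of the $T_i$ is of order $(\lambda^2L)^{-1}$, and one might expect all of them
to be small. Dorokhov \cite{Do} predicted in 1984 that their density is instead
\begin{equation}\label{bimodal}
 \frac{\cG}{2T\sqrt{1-T}},
\end{equation}
where $\cG$ is the conductance. The current is thus carried by a small fraction
of the channels, some of which are almost transparent. This law explains the
reduction of shot noise in metals by the factor $1/3$ \cite{BB}, and it
underlies the transmission of shaped light through opaque media. See
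\cite{Be,GG} for the background.

The physics literature has two main derivations of \eqref{bimodal}. The DMPK
theory \cite{Do,MPK} replaces \eqref{H} by an isotropic ensemble of transfer
matrices. Nazarov \cite{N}, and more recently Gaspard and Goetschy \cite{GG},
use a formal semiclassical equation for a matrix Green function. The shape of
the eigenchannels inside the sample has been studied numerically and
heuristically \cite{Ch,Da}, and is listed as an unresolved question in
\cite{GG}.

The closest rigorous works known to us are those of Bachmann, Butz and De Roeck
\cite{BD,BBD}; see also \cite{VV}. They let $\lambda\to0$ at a \emph{fixed}
number of channels and fixed $\lambda^2L$, for a variant of \eqref{H} with weak
transverse hopping. This produces a matrix diffusion, whose conductance is
analyzed by further limits. Fine results on the DMPK ensemble itself are in
\cite{WW}. The recent preprints \cite{O} treat fixed disorder, and their subject
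is the spectral type. We know of no proof of \eqref{bimodal}, or of the factor
$1/3$, for the Hamiltonian \eqref{H}. In this paper we prove both, and we find
the eigenchannel profile, for lengths up to $\lambda^{-2-\kappa}$. Cubes, $W=L$,
are included.

Our starting point is the idea by which Erd\H os, Salmhofer and Yau \cite{ESY}
derived the heat equation for the Anderson model. Once immediate recollisions
are put into the propagator, everything other than the ladder diagrams is
smaller by a power of $\lambda$. The gain comes from the curvature of the
isoenergy surface, through integrals with two and four denominators
\cite{ESY,ES}, and it can be spent on passing the kinetic scale by a power of
$\lambda$. We use this idea in the resolvent form due to Black, Drogin and
Hern\'andez \cite{BDH}. There the four denominator integral becomes an $\ell^4$
norm of the Green function, and Gaussian concentration replaces the summation of
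graphs.

Two obstacles separate these works from \eqref{bimodal}. First, the $T_i$ are
defined at a real energy, which corresponds to infinite time, so long-lived
resonances must be excluded. Second, $\Tr(t^*t)^n$ contains $2n$ Green
functions, and its leading term is not a single ladder. We avoid expanding it.
Let $P$ and $P'$ project onto the scattering states that enter, respectively
leave, on the left, and put $J=P-P'$ and $X=P+P'-1$. We compute the mean force
that the potential exerts on the mixture of scattering states with weight $X^n$.
Up to small errors it is a sum of products of a density and a current, and the
currents do not depend on the position. The resulting hierarchy is solved by
taking a logarithm.

We borrow the following ideas: (i) renormalization and ladder dominance
\cite{ESY}; (ii) concentration through $\ell^4$ norms, and the transfer of
$\ell^p$ bounds from the kinetic scale \cite{BDH}; (iii) the self-consistent
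ladder equation \cite{EKYY,BDH}; (iv) moving the spectral parameter together
with the variance \cite{SW,YY}; (v) the algebra of two projections \cite{ASS}.
The new steps are the norm bound on the Green function of the open sample at a
real energy, a local equilibrium theorem valid for all mixtures of scattering
states, and the force hierarchy. Apart from standard Gaussian inequalities and
Littman's theorem, all estimates are proved here.

\section{Statement of the main result}

\subsection{Notations}

Write $x=(x_1,x_\perp)$. The set $\{x_1=j\}$ is the $j$-th \emph{layer}. It has
$A:=W^{d-1}$ sites, and $u_j$ denotes the restriction of a function $u$ to it.
The symbol of $H_0$ is $e(p)=-2\sum_{i=1}^d\cos p_i$. We fix an energy
\begin{equation}\label{E}
 E\in(-2d,2d),\qquad E\neq0,\qquad E\notin 2d+4\bZ .
\end{equation}
With $\rd p$ the normalized measure on $[-\pi,\pi]^d$, put
\[
 \nu:=\int\delta(e(p)-E)\,\rd p,\qquad
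 \sigma:=\frac1\nu\int4\sin^2p_1\;\delta(e(p)-E)\,\rd p,\qquad
 \cG:=\frac{\sigma A}{\lambda^2L}.
\]

Let $H_\perp$ be the part of $H_0$ acting within a layer. Its eigenfunctions are
plane waves, labelled by $A$ momenta $k$, and $\Av_k$ is the average over them.
Let $E_k$ be the eigenvalue of $E-H_\perp$ in the mode $k$. The mode is
\emph{open} if $|E_k|<2$. In that case we write $E_k=-2\cos\phi_k$ with
$0<\phi_k<\pi$, and $v_k:=2\sin\phi_k$. In an open mode, a bounded solution of
$H\psi=E\psi$ has the form
\begin{equation}\label{amp}
\begin{split}
 &v_k^{-1/2}\big(a_k^-e^{i\phi_k(j-1)}+b_k^-e^{-i\phi_k(j-1)}\big),\qquad j\le1,\\
 &v_k^{-1/2}\big(a_k^+e^{-i\phi_k(j-L)}+b_k^+e^{i\phi_k(j-L)}\big),\qquad j\ge L.
\end{split}
\end{equation}
Almost surely there is exactly one bounded solution for each choice of the
incoming amplitudes $a=(a^-,a^+)$; see Section \ref{sec:red}. The matrix $t$
maps $a^-$ to $b^+$ when $a^+=0$. Choose an orthonormal eigenbasis of $t^*t$
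with eigenvalues $T_i$. The eigenchannel $\psi_i$ is the solution for which
$a^-$ is the $i$-th eigenvector and $a^+=0$.

\subsection{Main theorem}

\begin{theorem}\label{main}
Let $d\ge2$ and let $E$ satisfy \eqref{E}. Fix $0<\kappa<1/20$ and $D\ge2$. Let
$L$ and $W$ depend on $\lambda$ in such a way that
\begin{equation}\label{scale}
 \lambda^2L\to\infty,\qquad L\le\lambda^{-2-\kappa},\qquad
 \lambda^{-2}\le W\le\lambda^{-D}
\end{equation}
as $\lambda\to0$. Then for all $f,\varphi\in C[0,1]$ we have, in probability,
\begin{equation}\label{law}
 \frac1\cG\sum_iT_if(T_i)\;\longrightarrow\;\int_0^1\frac{f(T)}{2\sqrt{1-T}}\,\rd T
\end{equation}
and
\begin{multline}\label{profile}
 \frac1{|\Lambda|}\sum_{x\in\Lambda}\varphi\Big(\frac{x_1}L\Big)
 \sum_if(T_i)|\psi_i(x)|^2\\
 \longrightarrow\;2\nu\int_0^1\!\!\int_0^\infty\varphi(s)\,
 f\Big(\frac1{\cosh^2\theta}\Big)\,\sin(\pi s)\,
 \frac{\cosh(2(1-s)\theta)}{\cosh^2\theta}\,\rd\theta\,\rd s .
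\end{multline}
\end{theorem}

{\it Remarks.} (i) The case $f=1$ of \eqref{law} identifies the conductance with
its Drude value $\cG$. The case $f=1-T$ then gives
\[
 \sum T_i(1-T_i)\Big/\sum T_i\;\longrightarrow\;1/3 .
\]
For fixed $0<T<1$, the number of eigenvalues in $[T,1]$ is
$(1+o(1))\,\cG\,{\rm artanh}\sqrt{1-T}$. Thus $\max_iT_i\to1$, while the average
of the $T_i$ tends to zero.

\medskip

(ii) In the variable $\theta$ given by $T=\cosh^{-2}\theta$, the eigenvalues
have constant density $\cG$. Dividing \eqref{profile} by this density gives the
mean intensity of one eigenchannel, summed over the layer at depth $sL$:
\[
 \frac{2\nu}{\sigma}\,\lambda^2L\,\sin(\pi s)\,
 \frac{\cosh(2(1-s)\theta)}{\cosh^2\theta}.
\]
At $T=1$ this is an arch of a sine curve. Its height exceeds the incident
intensity by a factor of order $\lambda^2L$.

\medskip

(iii) The number $1/20$ is an artifact of the proof. We make no claim about
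$L\to\infty$ at fixed $\lambda$, where for $d=2$ the law is expected to fail
because of localization. We also do not treat non-Gaussian potentials.

\section{Preparations}

Constants $c,C>0$ may depend on all fixed parameters, but not on $\lambda$. The
norm of a matrix from $\ell^p$ to $\ell^q$ is $\|Z\|_{p\to q}$, and
$\|Z\|=\|Z\|_{2\to2}$. Thus $\|Z\|_{1\to q}$ is the largest $\ell^q$ norm of a
column. We write $Z=\re Z+i\im Z$ with Hermitian $\re Z$ and $\im Z$. The
diagonal part of $Z$ is $\diag Z$, and $I_y$ is the projection onto the site
$y$.

\subsection{Reduction to the sample}\label{sec:red}

For $\im z>0$ let $\xi(z)$ be the root of $\xi+\xi^{-1}=-z$ with $|\xi|<1$, and
extend it continuously to real $z$. Then $\xi(E_k)=e^{i\phi_k}$ for open modes,
and $\xi(E_k)$ is real for the others. Let $\Xi=\xi(E-H_\perp)$. Define $K_0$ on
$\ell^2(\Lambda)$ by restricting $H_0-E$ to $\Lambda$ and subtracting $\Xi$ on
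each of the layers $1$ and $L$.

Let $\cH$ be the space of amplitudes $a=(a^-,a^+)$. It consists of two copies of
the span of the open modes, so $\dim\cH\le2A$. Transposes and complex conjugates
on $\cH$ refer to a basis of real functions. Let $v$ be multiplication by $v_k$.
Let $B:\cH\to\ell^2(\Lambda)$ put $v^{1/2}a^-$ on layer $1$ and $v^{1/2}a^+$ on
layer $L$. Then $B$ is real, $K_0^T=K_0$ and $\im K_0=-\frac12BB^*$. For
$\im\zeta\ge0$ define
\[
 G_\zeta:=(K_0+V-\zeta)^{-1}.
\]
The inverse exists almost surely also at $\zeta=0$, since the determinant is a
nonzero polynomial in $V$. We have $G_\zeta^T=G_\zeta$,
$\|G_\zeta\|\le1/\im\zeta$, and the Ward identity
\begin{equation}\label{ward}
 \im G_\zeta=G_\zeta\big(\tfrac12BB^*+\im\zeta\big)G_\zeta^*
 =G_\zeta^*\big(\tfrac12BB^*+\im\zeta\big)G_\zeta .
\end{equation}

As in \cite{FL}, put
\[
 \Psi:=G_0B,\qquad S:=1+iB^*\Psi .
\]
Extend $u=\Psi a$ by $u_0=\Xi u_1+v^{1/2}a^-$ and $u_{L+1}=\Xi u_L+v^{1/2}a^+$,
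and further by the free equation. Substitution into \eqref{amp} shows that this
is the unique bounded solution with incoming amplitudes $ia$, and that its
outgoing amplitudes are $-iSa$. We write $\Psi_ja:=u_j$. Unless layers $0$ or
$L+1$ appear explicitly, $\Psi$ is regarded as a map into $\ell^2(\Lambda)$. By
\eqref{ward},
\begin{equation}\label{ids}
 S^*S=1,\qquad S^T=S,\qquad \Psi\Psi^*=2\im G_0,\qquad S\Psi^*=B^*G_0 .
\end{equation}

Let $P(a^-,a^+):=(a^-,0)$ and
\[
 P':=S^*PS,\qquad J:=P-P',\qquad X:=P+P'-1 .
\]
As for any two projections \cite{ASS},
\begin{equation}\label{alg}
 J^2+X^2=1,\qquad JX=-XJ,\qquad [J^2,P]=0 .
\end{equation}
It follows that $\Tr X^bJ=0$ for $b\ge1$. This holds for $b=0$ as well, since
$\Tr P=\Tr P'$. The two diagonal blocks of $J^2$ are $t^*t$ and $(t^T)^*t^T$, so
\begin{equation}\label{mom}
 \Tr J^2X^{2b}=2\sum_iT_i(1-T_i)^b .
\end{equation}

For an operator $w$ on $\cH$ put $\rho[w]:=\Psi w\Psi^*$. By \eqref{ids} we have
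$\overline\Psi=\Psi S^*$, hence $\overline{\rho[w]}=\rho[S^*\overline wS]$. The
map $w\mapsto S^*\overline wS$ exchanges $P$ and $P'$. For real $f$, the
Hermitian matrix $\rho[Jf(J^2)]$ therefore has purely imaginary entries, and its
diagonal vanishes. Since $2P=1+X+J$, we get
\begin{equation}\label{chan}
 \sum_if(T_i)|\psi_i(x)|^2=\rho[Pf(J^2)](x,x)
 =\tfrac12\,\rho\big[(1+X)f(1-X^2)\big](x,x).
\end{equation}

The current of a solution is the same between any two consecutive layers.
Evaluating it at $j=0$ by \eqref{amp} gives
\begin{equation}\label{current}
 i\big(\Psi_{j+1}^*\Psi_j-\Psi_j^*\Psi_{j+1}\big)=J,\qquad 0\le j\le L .
\end{equation}
Let $U:=H_\perp-E$. The \emph{density} $\cN_j$ and the \emph{momentum flux}
$\cF_j$ are the real symmetric operators with quadratic forms
\[
 \langle u,\cN_ju\rangle=\|u_j\|^2,\qquad
 \langle u,\cF_ju\rangle=\|u_j\|^2+\|u_{j+1}\|^2-\re\langle u_{j+1},Uu_j\rangle .
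\]
A solution satisfies $u_{j+1}+u_{j-1}=(U+V)u_j$, and hence
\begin{equation}\label{force}
 \langle u,(\cF_j-\cF_{j-1})u\rangle=\re\langle u_{j+1}-u_{j-1},Vu_j\rangle .
\end{equation}
An open mode contributes $\frac12v_k(|a_k^-|^2+|b_k^-|^2)$ to the form $\cF_0$.
Any other mode contributes a multiple of $1+\xi(E_k)^2+E_k\xi(E_k)=0$. The right
end is analogous, so
\begin{equation}\label{ends}
\begin{split}
 \Psi^*\cF_0\Psi&=\tfrac12\big(Pv+P'S^*vS\big),\\
 \Psi^*\cF_L\Psi&=\tfrac12\big((1-P)v+(1-P')S^*vS\big).
\end{split}
\end{equation}

\subsection{Renormalization}

Fix $\gamma$ with $2\kappa<\gamma<1/10$ and set
\begin{equation}\label{param}
 \tau:=\lambda^{-\gamma},\qquad \eta:=\lambda^2/\tau,\qquad
 \e:=\lambda^{1/2}\tau^3,\qquad \e_1:=\e\tau^{3/2}.
\end{equation}
These choices ensure that
\begin{equation}\label{small}
 \e\le\lambda^{1/5},\qquad \eta\lambda^2L^2\le\lambda^{\gamma-2\kappa},\qquad
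 \lambda^2L\,\e_1\le\lambda^{1/2-5\gamma}.
\end{equation}
We write $O(\lambda^\infty)$ for a quantity that is $O(\lambda^q)$ for every
$q$. An event has \emph{overwhelming probability} if its complement has
probability $O(\lambda^\infty)$. As in \cite{EKYY}, $Y\prec b$ or $Y=O_\prec(b)$
means that, for each fixed $a>0$, $|Y|\le\lambda^{-a}b$ with overwhelming
probability. The notation also applies to deterministic $Y$. All such bounds are
uniform in the sites and in the spectral parameters. Since $|\Lambda|$ is
polynomial in $1/\lambda$, they survive taking a maximum over sites.

The self-energy is $\lambda^2m$, where
\[
 m:=\int\frac{\rd p}{e(p)-E-i0},\qquad \im m=\pi\nu>0 .
\]
We compare $G_\zeta$ with the renormalized propagators
\[
 M:=(K_0-\om)^{-1},\qquad R:=(H_0-E-\om)^{-1},\qquad \om=\zeta+\lambda^2m .
\]
The operator $R$ acts on the whole cylinder. When it is combined with matrices
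on $\Lambda$, its restriction to $\Lambda$ is meant. In the mode $k$ it has the
kernel
\begin{equation}\label{mode}
 g_k\,\xi_k^{|j-j'|},\qquad \xi_k:=\xi(E_k+\om),\qquad g_k:=(\xi_k^{-1}-\xi_k)^{-1}.
\end{equation}
We will need the two layer sums
\[
 \beta(j):=\sum_{y_1=j}|R(0,y)|^2=\Av_k|g_k|^2|\xi_k|^{2|j|},\qquad
 F(j):=\sum_{y_1=j}R(0,y)^2=\Av_k\,g_k^2\xi_k^{2|j|}.
\]

\begin{lemma}\label{le:prop}
Let $\lambda^2/C\le|\om|\le2$ and $\im\om\ge|\om|/C$. Then
\begin{align}
 &|R(x,x)-m|\prec|\om|^{1/2},\qquad
 \|R\|_{1\to2}+\|M\|_{1\to2}\prec|\om|^{-1/2},\label{p1}\\
 &\|R\|_{1\to4}+\|R\|_{6/5\to6}\prec1,\label{p2}\\
 &\beta(0)+\sum_j|F(j)|\prec|\om|^{-1/2},\label{p3}\\
 &\|M-R\|_{1\to\infty}\prec|\om|^{1/2},\qquad
 \|M-R\|_{1\to2}\prec|\om|^{-1/4}.\label{p4}
\end{align}
If in addition $|\om|\le C\lambda^2$, then
\begin{equation}\label{p5}
 \beta(j)\ge c\quad\mbox{for }|j|\le\lambda^{-2},\qquad
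 \sum_j(1+\lambda^4j^2)\beta(j)\le C\lambda^{-2}.
\end{equation}
\end{lemma}

The proof is in the Appendix. The bounds \eqref{p2} and \eqref{p3} take the
place of the Four and Two Denominator Lemmas of \cite{ESY}.

\subsection{Gaussian calculus and truncation}\label{sec:trunc}

Let $\partial_y=\partial/\partial V_y$, so that
$\partial_yG_\zeta=-G_\zeta I_yG_\zeta$. Integration by parts,
$\bE V_yY=\lambda^2\bE\partial_yY$, gives for $G=G_\zeta$
\begin{equation}\label{dyson}
 \bE G-M=\lambda^2\,\bE\big[M\diag(G-m)\,G\big].
\end{equation}
We also use the Gaussian inequality
$\bE|Y-\bE Y|^q\le C_q\bE(\lambda^2\sum_y|\partial_yY|^2)^{q/2}$, $q\ge2$; see
\cite{Pi}. Suppose that $Y$ is a random matrix and that $\partial_yY$ is a sum
of boundedly many terms $ZI_yZ'$, where all matrices are polynomially bounded in
$1/\lambda$. If $\|Z^T\|_{1\to4}\|Z'\|_{1\to4}\prec b$ for each term, with
$b\ge1$, then the Schwarz and Markov inequalities give
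\begin{equation}\label{conc}
 \|Y-\bE Y\|_{1\to\infty}\prec\lambda b .
\end{equation}

For $\im\zeta\ge\eta$ the polynomial bounds are deterministic. Using only such
$\zeta$, we will show in Proposition \ref{pr:gap} that $\|G_0\|\le1/\eta$ with
overwhelming probability. To work at $\zeta=0$ we then truncate. Let
$\chi=\chi_0(\eta^2|\Lambda|^{-1}\Tr G_0G_0^*)$, where $0\le\chi_0\le1$ is
smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. \emph{In every
argument concerning $\zeta=0$, $\bE Y$ means $\bE\chi Y$.}

On the support of $\chi$, the matrices $G_{ih}$, $h\ge0$, their derivatives, and
$\nabla\chi$ are polynomially bounded. Moreover $\chi=1$ and $\nabla\chi=0$ with
overwhelming probability. Hence \eqref{conc} remains valid, and integration by
parts holds up to errors $O(\lambda^\infty)$, which we omit. In both cases,
bounds $Y\prec b$ pass to expectations, and expectations are invariant under
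translations of $x_\perp$.

\section{The proof of the Main Theorem \ref{main}}

From now on $w$ is a fixed polynomial in $P$ and $P'$. Define
\[
 \varrho_w(j):=\frac1A\bE\Tr w\Psi^*\cN_j\Psi,\qquad
 \Pi_w(j):=\frac1A\bE\Tr w\Psi^*\cF_j\Psi,\qquad
 \mu_b:=\frac1A\bE\Tr J^2X^b .
\]
For $w=X^n$ we write $\varrho_n$ and $\Pi_n$. Transverse translations act on
$\cH$ by unitaries that commute with $P$. Hence
$\varrho_w(j)=\bE\rho[w](y,y)$ for every $y$ in layer $j$.

The Main Theorem follows from three statements. The first allows us to factorize
expectations.

\begin{theorem}[Concentration]\label{th:conc}
Let $\om=\lambda^2m$. Then
\[
 \|G_0-R\|_{1\to\infty}\prec\e,\qquad
 \|\rho[w]-\bE\rho[w]\|_{1\to\infty}\prec\e .
\]
\end{theorem}

By \eqref{ids} and \eqref{p1}, this implies $\rho[1](x,x)=2\pi\nu+O_\prec(\e)$.
By the Schwarz inequality, all entries of $\rho[w]$ are then bounded by a
constant with overwhelming probability.

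The second statement says that the momentum flux is proportional to the density,
and that the density does not oscillate on the lattice scale.

\begin{theorem}[Local equilibrium]\label{th:eq}
There are bounded real numbers $c_\lambda$, independent of $w$, such that for
every $\varphi\in C_c^\infty(0,1)$
\begin{equation}\label{eq1}
 \frac1L\sum_j\varphi(j/L)\big(\Pi_w(j)-c_\lambda\varrho_w(j)\big)\to0 .
\end{equation}
Moreover,
\begin{equation}\label{eq2}
 \lambda^2\sum_{j=1}^{L-1}|\varrho_w(j+1)-\varrho_w(j)|\to0 .
\end{equation}
\end{theorem}

The third statement evaluates the mean force.

\begin{theorem}[Momentum balance]\label{th:bal}
For each $n\ge0$, uniformly in $0\le j\le L$,
\begin{equation}\label{bal}
 \Pi_n(j)=\Pi_n(0)-\frac{\lambda^2}2\sum_{a+b=n-1}\mu_b\sum_{i=1}^j\varrho_a(i)+o(1).
\end{equation}
Here $a,b\ge0$, and the sum is empty for $n=0$.
\end{theorem}

{\it Proof of Theorem \ref{main} from Theorems \ref{th:conc}--\ref{th:bal}.}
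By \eqref{ends}, $\Pi_n(0)$ and $\Pi_n(L)$ are bounded. Since
$\varrho_0=2\pi\nu+o(1)$, the case $n=1$ of \eqref{bal} shows that
\begin{equation}\label{mub}
 |\mu_b|\le\mu_0\le C/(\lambda^2L)\to0 .
\end{equation}

Next we find the boundary values. We have
\begin{align*}
 (X-1)P&=-JP,& (X+1)(1-P)&=-J(1-P),\\
 (X-1)P'&=JP',& (X+1)(1-P')&=J(1-P').
\end{align*}
In the trace against \eqref{ends} we may therefore replace $X^n$ by $1$ at the
left end, and by $(-1)^n$ at the right end. The error is at most
$Cn(A\Tr J^2)^{1/2}$, which contributes $O(\sqrt{\mu_0})$ to $\Pi_n$. Further,
$\Av_k(4-E_k^2)_+^{1/2}\to\pi\nu\sigma$, as one sees by performing the $p_1$
integration in the definition of $\sigma$. Hence
\[
 \Pi_n(0)\to\pi\nu\sigma,\qquad \Pi_n(L)\to(-1)^n\pi\nu\sigma .
\]
The case $n=0$ of \eqref{bal}, together with \eqref{eq1} for $w=1$, now gives
$c_\lambda\to\sigma/2$.

By \eqref{bal} and \eqref{mub}, the functions $s\mapsto\Pi_n(\lceil sL\rceil)$
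are within $o(1)$ of uniformly Lipschitz functions. Any sequence $\lambda\to0$
thus has a subsequence along which, for all $n$ and $b$,
\[
 \frac{\lambda^2L}\sigma\,\mu_b\to\bar\mu_b,\qquad
 \frac{\Pi_n(\lceil sL\rceil)}{\pi\nu\sigma}\to q_n(s)\quad\mbox{uniformly on }[0,1].
\]
By \eqref{eq1}, the bounded functions $\varrho_n(\lceil sL\rceil)$ converge
weak-$*$ to $2\pi\nu q_n(s)$. In particular $|q_n|\le1$. In the limit,
\eqref{bal} becomes
\[
 q_n'=-\sum_{a+b=n-1}q_a\,\bar\mu_b,\qquad q_n(0)=1,\qquad q_n(1)=(-1)^n .
\]
For $|z|>1$ set $q(z,s)=\sum_nq_n(s)z^{-n-1}$ and
$\bar\mu(z)=\sum_b\bar\mu_bz^{-b-1}$. Then
\[
 \partial_sq=-\bar\mu(z)\,q,\qquad q(z,0)=\frac1{z-1},\qquad q(z,1)=\frac1{z+1}.
\]
Since $\bar\mu(\infty)=0$, the two boundary values force
\[
 \bar\mu(z)=\log\frac{z+1}{z-1}=\int_{-1}^1\frac{\rd r}{z-r},
\]
and, for $0<s<1$,
\[
 q(z,s)=\frac1{z-1}\Big(\frac{z-1}{z+1}\Big)^s
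 =\frac{\sin\pi s}\pi\int_{-1}^1\frac{(1-r)^{s-1}(1+r)^{-s}}{z-r}\,\rd r .
\]
The last equality is Stieltjes inversion. The limits do not depend on the
subsequence, so the whole family converges.

In particular $\cG^{-1}\bE\Tr J^2X^{2b}\to2\int_0^1r^{2b}\,\rd r$. By
\eqref{current}, $\Tr J^2X^{2b}$ is a sum of $2A$ entries of $\rho[JX^{2b}]$
with coefficients $\pm i$. It therefore differs from its mean by
$O_\prec(A\e)$, which is negligible compared with $\cG$ by \eqref{small}. With
\eqref{mom} and $T=1-r^2$, this proves \eqref{law} for polynomials $f$.

For polynomial $f$, \eqref{chan} and Theorem \ref{th:conc} show in the same way
that the left side of \eqref{profile} converges to
\[
 \nu\int_0^1\varphi(s)\sin(\pi s)\int_{-1}^1f(1-r^2)
 \Big(\frac{1+r}{1-r}\Big)^{1-s}\rd r\,\rd s .
\]
The substitution $r=\pm\tanh\theta$ gives \eqref{profile}. Finally, both left
sides are integrals against positive measures whose total masses converge. The
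Weierstrass theorem extends the result to continuous $f$. $\;\;\Box$

\section{Estimates on the Green function}

\subsection{Up to the kinetic scale}

\begin{lemma}\label{le:kin}
Fix $0<a<1$. Let $\lambda^{2-a}\le\delta\le1$, $G=G_{i\delta}$ and
$\om=i\delta+\lambda^2m$. Then $\|G-R\|_{1\to\infty}\prec\delta^{1/2}$, and
\begin{equation}\label{kin}
 \|G\|_{1\to6}+\|GB\|_{2\to6}+\delta^{1/2}\|G\|_{2\to6}
 +\delta^{1/2}\|G\|_{1\to2}\prec1 .
\end{equation}
\end{lemma}

{\it Proof.} Suppose that $\|G-R\|_{1\to\infty}\prec b$ for a number
$b\in[\delta^{1/2},\lambda^{-a/4}]$. Then
$\|G\|_{1\to2}\prec\lambda^{-a/8}\delta^{-1/2}$ by \eqref{ward}. By \eqref{p1}
and \eqref{p2},
\[
 \|G\|_{1\to4}^2\le2\|R\|_{1\to4}^2+2\|G-R\|_{1\to\infty}\|G-R\|_{1\to2}
 \prec1+b\lambda^{-a/8}\delta^{-1/2}.
\]
So \eqref{conc} bounds the entries of $G-\bE G$ by
$O_\prec(\lambda+\lambda^{3a/8}b)$. By \eqref{dyson} and the Schwarz inequality,
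the entries of $\bE G-M$ are $O_\prec(\lambda^{2-a/8}\delta^{-1}b)$, and
$\lambda^{2-a/8}\delta^{-1}\le\lambda^{7a/8}$. In view of \eqref{p4}, we may
replace $b$ by $\max(\delta^{1/2},\lambda^{3a/8}b)$. After boundedly many
repetitions we reach $b=\delta^{1/2}$.

For $\delta=1$ the initial assumption is trivial. Suppose that the conclusion
holds at $\delta$, and let $\lambda^{a/4}\delta\le\delta'\le\delta$. The
identity $G_{i\delta'}=G+i(\delta'-\delta)G_{i\delta'}G$ gives first
$\|G_{i\delta'}\|_{1\to2}\prec(\delta/\delta')\delta^{-1/2}$, and then
$\|G_{i\delta'}\|_{1\to\infty}\prec\delta/\delta'$. Thus the initial assumption
holds at $\delta'$ with $b=\lambda^{-a/4}$. Boundedly many such steps cover the
whole range of $\delta$.

Since $\|G-R\|\le2/\delta$, the Riesz--Thorin theorem gives
$\|G-R\|_{6/5\to6}\prec(\delta^{1/2})^{2/3}\delta^{-1/3}=1$. Hence
$\|G\|_{6/5\to6}\prec1$ by \eqref{p2}. By \eqref{ward}, for every $u$,
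\[
 \tfrac12\|B^*G^*u\|_2^2+\delta\|G^*u\|_2^2\le\|G\|_{6/5\to6}\|u\|_{6/5}^2 .
\]
Now \eqref{kin} follows by duality. $\;\;\Box$

\subsection{Beyond the kinetic scale}

Call $\zeta$ \emph{admissible} if $\im\zeta\ge\eta$ and $|\zeta|\le C\eta$. Once
Proposition \ref{pr:gap} has been proved, $\zeta=0$ is also called admissible,
with the convention of Section \ref{sec:trunc}. In either case
$\|G_\zeta\|\prec1/\eta$.

\begin{lemma}\label{le:loc}
Let $\zeta$ be admissible, $G=G_\zeta$ and $\om=\zeta+\lambda^2m$. Then
\begin{gather}
 \|G\|_{1\to4}\prec\tau\lambda^{-1/4},\qquad
 \|G\|_{2\to4}\prec\tau\lambda^{-5/4},\label{four}\\
 \|G-R\|_{1\to\infty}\prec\e,\qquad \|\bE G-R\|_{1\to2}\prec\e/\lambda,\qquad
 \|G\|_{1\to2}\prec\eta^{-1/2}.\label{loc}
\end{gather}
\end{lemma}

{\it Proof.} We consider more generally $G=G_{\zeta+ih}$ and
$\om=\zeta+ih+\lambda^2m$, where $0\le h\le\lambda^{3/2}$. By the resolvent
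identity, $\|G\|\le\min(2\|G_\zeta\|,1/h)$. Put $\delta=\max(h,\lambda^{2-a})$,
so that $\delta\|G\|\prec\lambda^{-a}\tau$. In
\[
 G=G_{i\delta}+(\zeta+ih-i\delta)\,G_{i\delta}G
\]
the two resolvents commute, and the scalar factor is at most $2\delta$ in
modulus. Hence \eqref{kin} gives successively
\[
 \|G\|_{1\to2}+\|G\|_{2\to6}\prec\lambda^{-a}\tau\delta^{-1/2},\qquad
 \|G\|_{1\to6}\prec\lambda^{-a}\tau .
\]
As $a$ is arbitrary, $\|G\|_{1\to2}+\|G\|_{2\to6}\prec\tau/\lambda$ and
$\|G\|_{1\to6}\prec\tau$. The inequality $\|u\|_4\le\|u\|_2^{1/4}\|u\|_6^{3/4}$
now gives \eqref{four}, and \eqref{conc} gives
\begin{equation}\label{fluc}
 \|G-\bE G\|_{1\to\infty}\prec\lambda^{1/2}\tau^2 .
\end{equation}

It remains to find the mean. The diagonal matrix $\Delta:=\diag(\bE G-m)$ is
constant on each layer. By \eqref{dyson}, \eqref{fluc} and
$\|M\|\le C\lambda^{-2}$,
\begin{equation}\label{mean}
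 \bE G-M=\lambda^2M\Delta\,\bE G+Z,\qquad
 \|Z\|_{1\to\infty}\prec\e,\qquad \|Z\|_{1\to2}\prec\e/\lambda .
\end{equation}
Assume that $\|\Delta\|\le\lambda^{1/10}$. Then $\|\lambda^2M\Delta\|\le1/2$, so
\begin{equation}\label{mean2}
 \|\bE G-M\|_{1\to2}\prec(\|\Delta\|+\e)/\lambda .
\end{equation}
Because $\Delta$ is constant on layers, \eqref{p1}, \eqref{p3} and \eqref{p4}
yield
\[
 \lambda^2|(M\Delta M)(x,x)|\le\lambda^2\|\Delta\|
 \sum_j\Big|\sum_{y_1=j}M(x,y)^2\Big|
 \prec\lambda^2|\om|^{-3/4}\|\Delta\|\le C\lambda^{1/2}\|\Delta\| .
\]
Taking the diagonal of \eqref{mean}, we conclude that
\[
 \|\Delta\|\prec\e+\lambda^{1/2}\|\Delta\|+\|\Delta\|^2 .
\]
Thus $\|\Delta\|\le\lambda^{1/10}$ implies the much stronger bound
$\|\Delta\|\prec\e$.

The assumption holds at $h=\lambda^{3/2}$. This follows from Lemma \ref{le:kin},
since the entries of $G-G_{ih}=\zeta GG_{ih}$ are then $O_\prec(\eta/h)$. As
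$\Delta$ is continuous in $h$, we get $\|\Delta\|\prec\e$ down to $h=0$. The
first two bounds in \eqref{loc} now follow from \eqref{fluc}--\eqref{mean2} and
\eqref{p4}. For $\im\zeta\ge\eta$ the third follows from the first and
\eqref{ward}. For $\zeta=0$ use in addition $G_0=(1-i\eta G_0)G_{i\eta}$.
$\;\;\Box$

\subsection{The ladder equation}

The superscript $\#$ denotes either the adjoint or no operation.

\begin{lemma}\label{le:lad}
Let $\zeta$ be admissible and $G=G_\zeta$. Let $O$ be a deterministic matrix on
$\Lambda$ with $\|O\|\le C$, and put $Y=GOG^\#$. Then
$\|Y-\bE Y\|_{1\to\infty}\prec\tau^{5/2}\lambda^{-3/2}$ and
\begin{equation}\label{lad}
 \big\|\bE Y-R\,(O+\lambda^2\diag\bE Y)\,R^\#\big\|_{1\to\infty}
 \prec\lambda^{-2}\e_1 .
\end{equation}
\end{lemma}

{\it Proof.} Since $G^*=\overline G$, Lemma \ref{le:loc} gives
\[
 \|Y\|_{1\to\infty}\prec\tau\lambda^{-2},\qquad
 \|Y\|_{1\to2}\prec\tau^{3/2}\lambda^{-3},\qquad
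 \|Y\|_{1\to4}+\|Y^T\|_{1\to4}\prec\tau^{3/2}\lambda^{-9/4}.
\]
We have $\partial_yY=-GI_yY-YI_yG^\#$, so the first claim follows from
\eqref{conc}. Integrating by parts in $(K_0+V-\zeta)Y=OG^\#$, we obtain
\[
 \bE Y=MO\,\bE G^\#+\lambda^2\bE\big[M(\diag Y)G^\#\big]
 +\lambda^2\bE\big[M\diag(G-m)Y\big].
\]
The entries of the last term are
$O_\prec(\lambda^2\cdot\lambda^{-1}\cdot\e\cdot\tau^{3/2}\lambda^{-3})
=O_\prec(\lambda^{-2}\e_1)$. Replacing $\diag Y$ by its mean in the middle term
costs $O_\prec(\tau^3\lambda^{-3/2})=O_\prec(\lambda^{-2}\e)$. We are left with
$M(O+\lambda^2\diag\bE Y)\bE G^\#$, where the bracket has norm $O_\prec(\tau)$.
By \eqref{p4} and \eqref{loc}, replacing $M$ and $\bE G$ by $R$ costs
$O_\prec(\lambda^{-2}\e\tau)$. $\;\;\Box$

\medskip

The first consequence is that a particle stays in the sample no longer than
diffusion predicts.

\begin{lemma}\label{le:esc}
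For admissible $\zeta$ and $G=G_\zeta$ we have
\[
 \bE(GG^*)(x,x)\le C\lambda^2L^2,\qquad \|G\|_{1\to2}^2\prec\lambda^2L^2 .
\]
\end{lemma}

{\it Proof.} Put $n(x_1)=\bE(GG^*)(x,x)$. By \eqref{lad} with $O=1$ and by
\eqref{p5},
\[
 n(i)\le\lambda^2\sum_{j=1}^L\beta(i-j)n(j)+C\lambda^{-2},\qquad 1\le i\le L .
\]
The mass of the kernel is
$\lambda^2\sum_j\beta(j)=\lambda^2\im R(0,0)/\im\om\le1+O_\prec(\lambda)$. The
function $u(i)=5L^2-i^2$ is positive for $|i|\le2L$. Since $\beta$ is even,
\eqref{p5} gives for $1\le i\le L$
\[
 \lambda^2\sum_{j=1}^L\beta(i-j)u(j)\le\lambda^2\sum_{|j|\le L}\beta(j)u(i+j)
 \le u(i)+O_\prec(\lambda L^2)-c\lambda^{-4}\le u(i)-\frac c2\lambda^{-4}.
\]
Evaluating both inequalities at a point where $n/u$ is largest, we find
$\max n/u\le C\lambda^2$. This is the first claim. The second follows from the
fluctuation bound in Lemma \ref{le:lad}. $\;\;\Box$

\subsection{Passing to a real energy}

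\begin{proposition}\label{pr:gap}
With overwhelming probability, $\|G_0\|\le1/\eta$.
\end{proposition}

{\it Proof.} Since $G_0=(1+i\eta G_{i\eta})^{-1}G_{i\eta}$, it suffices to show
that $\eta\|G_{i\eta}\|\le1/2$. Let $V^s$ be the potential with variance $s$ in
place of $\lambda^2$, and put
\[
 G=(K_0+V^s-\zeta_s)^{-1},\qquad \zeta_s=i\eta+(\lambda^2-s)m,\qquad
 s_0:=\lambda^2-\frac{3\eta}{\im m}\le s\le\lambda^2 .
\]
Then $\im\zeta_s\ge\eta$ and $|\zeta_s|\le C\eta$. At $s=s_0$ we have
$\eta\|G\|\le1/4$. The proofs of Lemmas \ref{le:kin}--\ref{le:esc} apply
uniformly to any variance $s\in[\lambda^2/2,\lambda^2]$, with self-energy $sm$.
By \eqref{small}, for each $s$ we therefore have, with overwhelming probability,
\begin{equation}\label{good}
 \|\diag(G-m)\|+\eta\|G\|_{1\to2}^2\le\lambda^c .
\end{equation}

Fix $q>0$. Let $p=\lceil q|\log\lambda|\rceil$ and
$\Phi(G)=\Tr(\eta^2GG^*)^p\le|\Lambda|$. The heat equation for the Gaussian
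density gives
\[
 \frac{\rd}{\rd s}\bE\Phi=\bE\,\Phi'\big[G\diag(G-m)G\big]
 +\frac12\sum_y\bE\,\Phi''[GI_yG,\,GI_yG],
\]
where $\Phi'$ and $\Phi''$ are real directional derivatives. By H\"older's
inequality for traces, the first integrand is at most
$2p\,\eta^{-1}\|\diag(G-m)\|\,\Phi$ in modulus.

The second derivative is a sum of $2p(2p-1)$ terms
$\eta^{2p}Z_1(y,y)Z_2(y,y)$. Here $Z_1$ and $Z_2$ are alternating products of
$G$ and $G^*$, of lengths $l_1,l_2\ge2$ with $l_1+l_2=2p+2$. Since
$GG^*=\overline{G^*G}$, the matrices $|G|^l$ and $|G^*|^l$ have the same
diagonal. The polar decomposition and the Schwarz inequality give
$|Z_i(y,y)|\le|G|^{l_i}(y,y)$. The moments $|G|^l(y,y)$ are log-convex in $l$,
so
\[
 \eta^{2p}\sum_y|Z_1(y,y)Z_2(y,y)|\le\eta^{2p}\sum_y|G|^2(y,y)\,|G|^{2p}(y,y)
 \le\|G\|_{1\to2}^2\,\Phi .
\]

On the complement of \eqref{good}, both integrands are polynomially bounded.
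Hence
\[
 \frac{\rd}{\rd s}\bE\Phi\le2p^2\lambda^c\eta^{-1}\bE\Phi+O(\lambda^\infty).
\]
The interval of $s$ has length $O(\eta)$, so at $s=\lambda^2$ we have
$\bE\Phi\le2|\Lambda|16^{-p}+O(\lambda^\infty)$. If $\eta\|G_{i\eta}\|>1/2$,
then $\Phi>4^{-p}$. Since $4^p$ is polynomial in $1/\lambda$, this event has
probability at most $2|\Lambda|4^{-p}+O(\lambda^\infty)$. The claim follows
because $q$ is arbitrary. $\;\;\Box$

\medskip

From here on $G=G_0$ and $\om=\lambda^2m$. Lemmas \ref{le:loc}--\ref{le:esc} now
apply to $G$.

\section{Error terms: Proofs of Theorems \ref{th:conc} and \ref{th:eq}}

\subsection{Concentration}

The first bound in Theorem \ref{th:conc} is contained in \eqref{loc}. For the
second, put $Q_y:=\Psi^*I_y\Psi$. By \eqref{ids},
\begin{equation}\label{der}
 \partial_y\Psi=-GI_y\Psi,\qquad \partial_yS=-iSQ_y,\qquad
 \partial_yP'=i[Q_y,P'].
\end{equation}
Thus $\partial_y\rho[w]$ equals $-GI_y\rho[w]-\rho[w]I_yG^*$ plus a fixed number
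of terms $\rho[w']I_y\rho[w'']$, where $w'$ and $w''$ are again polynomials in
$P$ and $P'$.

By \eqref{ids}, $\|\Psi\|\prec\tau^{1/2}/\lambda$ and $\|\Psi^*\|_{1\to2}\prec1$.
Apply \eqref{kin} to $\Psi=G_{i\delta}B-i\delta G_{i\delta}\Psi$, with
$\delta=\lambda^{2-a}$ and $a$ arbitrarily small. This gives
$\|\Psi\|_{2\to6}\prec\tau^{1/2}$, and by interpolation
$\|\Psi\|_{2\to4}\prec\tau^{1/2}\lambda^{-1/4}$. So the rows and columns of every
$\rho[w']$ have $\ell^4$ norm $O_\prec(\tau^{1/2}\lambda^{-1/4})$. By
\eqref{four} and \eqref{conc}, the entries of $\rho[w]$ fluctuate by
$O_\prec(\lambda^{1/2}\tau^{3/2})$, which is $O_\prec(\e)$. $\;\;\Box$

\subsection{Local equilibrium}

The weight $w$ can be removed by a Schwarz inequality, which leaves only two
Green functions. For Hermitian $O$, \eqref{ids} gives
\begin{equation}\label{HS}
 \Big|\frac1A\bE\Tr w\Psi^*O\Psi\Big|^2\le\frac CA\,\bE\Tr(\Psi^*O\Psi)^2
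 =\frac{2C}A\,\bE\big[\Tr OGOG^*-\re\Tr OGOG\big].
\end{equation}
Let $O$ be deterministic and supported in $\Lambda$, with bounded norm and
bounded range. Put
\[
 \Theta:=\max_{\#}\max_{y\in\Lambda}|(R^\#OR)(y,y)| .
\]
We take the trace of \eqref{lad} against $O$, and use
$|\bE Y(y,y)|\le C\lambda^2L^2$ from Lemma \ref{le:esc}. The result is
\begin{equation}\label{kubo}
 \frac1A\big|\bE\Tr OGOG^\#\big|\le\frac1A\big|\Tr OROR^\#\big|
 +C\lambda^4L^3\Theta+O_\prec(L\lambda^{-2}\e_1).
\end{equation}

{\it Proof of \eqref{eq1}.} Let $u=R(\cdot,0)$ on the cylinder, and put
$\alpha(j)=\langle u,\cF_ju\rangle$. Then $\alpha(j)=\alpha(-1-j)$ and
$|\alpha(j)|\le C(\beta(j)+\beta(j+1))$. For real $\varphi$ define
\[
 c_\lambda:=\frac{\sum_j\alpha(j)}{\sum_j\beta(j)},\qquad
 O:=\sum_j\varphi(j/L)\,(\cF_j-c_\lambda\cN_j).
\]
The numbers $c_\lambda$ are bounded. We must show that \eqref{kubo} is $o(L^2)$.
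By \eqref{p5}, its first term is at most $CL\lambda^{-2}=o(L^2)$. The last term
is smaller. It remains to prove that $\Theta=o(\lambda^{-4}L^{-1})$.

For the adjoint we have
\[
 (R^*OR)(y,y)=\sum_j\varphi\Big(\frac{y_1+j}L\Big)
 \big(\alpha(j)-c_\lambda\beta(j)\big).
\]
Expand $\varphi$ around $y_1/L$. The constant term vanishes by the choice of
$c_\lambda$. The linear term is $O(\lambda^{-2}L^{-1})$, because
$\sum j\beta(j)=0$ and $\sum j\alpha(j)=-\frac12\sum\alpha(j)$. The remainder is
$O(\lambda^{-6}L^{-2})$ by \eqref{p5}. Both are $o(\lambda^{-4}L^{-1})$, since
$\lambda^2L\to\infty$.

For $(ROR)(y,y)$ the same formula holds with $F(j)$ in place of $\beta(j)$, and
with $\tilde\alpha(j)=u^T\cF_ju$ in place of $\alpha(j)$. By \eqref{mode}, for
$j\ge0$,
\[
 \tilde\alpha(-1-j)=\tilde\alpha(j)
 =\Av_k\,g_k^2\xi_k^{2j}\big(1+\xi_k^2+E_k\xi_k\big)
 =-\om\Av_k\,g_k^2\xi_k^{2j+1}.
\]
Hence $\sum|\tilde\alpha(j)|\le C$. Together with \eqref{p3} this gives
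$(ROR)(y,y)\prec\lambda^{-1}$, which is sufficient. $\;\;\Box$

\medskip

{\it Proof of \eqref{eq2}.} Let
$O=\sum_{j=1}^{L-1}\varsigma_j(\cN_{j+1}-\cN_j)$, with arbitrary deterministic
signs $\varsigma_j$. Since $\beta(j)$ decreases in $|j|$,
\[
 |(R^*OR)(y,y)|\le\sum_j|\beta(j+1)-\beta(j)|=2\beta(0),\qquad
 |(ROR)(y,y)|\le2\sum_j|F(j)| .
\]
So $\Theta\prec\lambda^{-1}$ by \eqref{p3}. As $O$ is diagonal, the first term
on the right of \eqref{kubo} is at most $2L\Theta$. Therefore
\[
 \Big|\lambda^2\sum_j\varsigma_j\big(\varrho_w(j+1)-\varrho_w(j)\big)\Big|^2
 \prec\lambda(\lambda^2L)^3+\lambda^2L\,\e_1 .
\]
By \eqref{scale} and \eqref{small}, the right side is bounded by a positive
power of $\lambda$. Choose for $\varsigma_j$ first the signs of the real parts
of the increments, and then those of the imaginary parts. $\;\;\Box$

\section{The main term: Proof of Theorem \ref{th:bal}}

We begin with an exact formula for $\partial_y\rho[X^n]$. Insert
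$G=\re G+\frac i2\Psi\Psi^*$ and $2P'=1+X-J$ into \eqref{der}. This gives
\[
 \partial_y\Psi=-(\re G)I_y\Psi-\frac i2\Psi Q_y,\qquad
 \partial_yX^n=\frac i2[Q_y,X^n]-\frac i2\sum_{a+b=n-1}X^a[Q_y,J]X^b .
\]
In the derivative of $\Psi X^n\Psi^*$, the two commutators $[Q_y,X^n]$ cancel.
What remains is
\begin{equation}\label{key}
\begin{split}
 \partial_y\rho[X^n]={}&-(\re G)I_y\rho[X^n]-\rho[X^n]I_y\re G\\
 &-\frac i2\sum_{a+b=n-1}\Big(\rho[X^a]I_y\rho[JX^b]-\rho[X^aJ]I_y\rho[X^b]\Big).
\end{split}
\end{equation}

Let $2\le j\le L-1$ and let $y$ lie in layer $j$. Denote its neighbors in the
layers $j\pm1$ by $y^\pm$, and put $\nabla Z:=Z(y,y^+)-Z(y,y^-)$. Note that
$\nabla(ZI_yZ')=Z(y,y)\nabla Z'$. By \eqref{force} and integration by parts,
\begin{equation}\label{ibp}
 \Pi_n(j)-\Pi_n(j-1)=\re\bE\,V_y\nabla\rho[X^n]
 =\lambda^2\re\bE\,\nabla\partial_y\rho[X^n].
\end{equation}

Put $h_w(j):=A^{-1}\bE\Tr\big[w\re(\Psi_{j+1}^*\Psi_j)\big]$ for $1\le j<L$.
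These numbers are bounded. Write $\dot h_w(j)=h_w(j)-h_w(j-1)$. By
\eqref{current}, $\im(\Psi_{j+1}^*\Psi_j)=-J/2$. Averaging over the layer, we
get
\[
 \bE\nabla\rho[w]=\dot h_w(j)-\frac iA\,\bE\Tr wJ .
\]
The last term vanishes for $w=X^b$, and it equals $-i\mu_b$ for $w=JX^b$.

Now insert \eqref{key} into \eqref{ibp}. By Theorem \ref{th:conc}, the
expectation of each product factorizes up to $O_\prec(\e)$. Moreover
$(\re G)(y,y)=\re m+O_\prec(\e)$, and $\nabla\re G\prec\e$ because
$R(y,y^+)=R(y,y^-)$. Since $\varrho_a$ and $\mu_b$ are real, we obtain
\begin{align*}
 \frac{\Pi_n(j)-\Pi_n(j-1)}{\lambda^2}={}&-\frac12\sum_{a+b=n-1}\varrho_a(j)\mu_b
 -(\re m)\,\dot h_{X^n}(j)+O_\prec(\e)\\
 &+\frac12\im\sum_{a+b=n-1}\Big(\varrho_a(j)\,\dot h_{JX^b}(j)
 -\varrho_{X^aJ}(j)\,\dot h_{X^b}(j)\Big).
\end{align*}

Multiply by $\lambda^2$ and sum over any interval of $j$. The errors
$O_\prec(\e)$ add up to $O_\prec(\lambda^2L\e)$, which tends to zero by
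\eqref{small}. The term with $\re m$ telescopes to $O(\lambda^2)$. After
summation by parts, each term in the second line contributes at most
\[
 C\lambda^2\Big(1+\sum_j|\varrho_w(j+1)-\varrho_w(j)|\Big)
\]
with $w=X^a$ or $w=X^aJ$. This tends to zero by \eqref{eq2}.

It remains to include the layers $j=1$ and $j=L$. Their contribution to the
right side of \eqref{bal} is $O(\lambda^2)$. Their contribution to the left side
is $O_\prec(\lambda)$. Indeed, use \eqref{force}, $\max_x|V_x|\prec\lambda$, and
$\Tr\Psi_j^*\Psi_j\prec A$. The last bound holds for $1\le j\le L$ by Theorem
\ref{th:conc}, and for $j=0,L+1$ by the definition of the extension. This proves
\eqref{bal}. $\;\;\Box$

\appendix

\section{Estimates on propagators}

We prove Lemma \ref{le:prop}. We write $R_\om$ when the dependence on $\om$
matters.

\subsection{The propagator on the cylinder}

If $E'$ satisfies \eqref{E}, then the surface $\{e=E'\}$ is smooth and has a
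nonzero principal curvature at every point. To see this, write $c_i=\cos p_i$
and $s_i=\sin p_i$. The vector with components $s_j$ and $-s_i$ in the positions
$i$ and $j$ is tangent to the surface. On this vector the Hessian of $e$ equals
\[
 2(c_is_j^2+c_js_i^2)=2(c_i+c_j)(1-c_ic_j).
\]
Suppose that all these numbers vanish. Some $s_i$ is nonzero, so $c_j=-c_i$ for
all $j\ne i$. If $d=2$, this means $E'=0$. If $d\ge3$, the same argument now
applies to every index. It forces all $c_j=0$, and again $E'=0$.

Littman's theorem \cite{Li} states that a smooth density on a compact
hypersurface with a nonzero principal curvature at every point has Fourier
transform $O(\langle x\rangle^{-1/2})$, where $\langle x\rangle=1+|x|$. This
stationary phase bound is locally uniform in smooth families. Let $\chi_1$ be a
smooth cutoff to a small neighborhood of $E$, equal to one near $E$, and put
\[
 f_x(E'):=\chi_1(E')\int e^{ip\cdot x}\,\delta(e(p)-E')\,\rd p .
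\]
A derivative in $E'$ replaces $e^{ip\cdot x}$ by
${\rm div}(e^{ip\cdot x}\nabla e/|\nabla e|^2)$. Hence
$|f_x|\le C\langle x\rangle^{-1/2}$ and $|f_x'|\le C\langle x\rangle^{1/2}$.

On $\bZ^d$, the kernel of $(H_0-E-\om)^{-2}$ is
\[
 \int\frac{f_x(E')\,\rd E'}{(E'-E-\om)^2}+O(1).
\]
We estimate the integral directly if $\langle x\rangle\ge1/|\om|$, and after one
integration by parts otherwise. In both cases the kernel is
$O(|\om|^{-1/2}\log(4/|\om|))$.

The kernels on the cylinder are sums over images. Shifting the $p$ integration
by an imaginary vector of length $c|\om|$ shows that the resolvent on $\bZ^d$
and its square are $O(|\om|^{-2}e^{-c|\om||x|})$. Thus the images at distance
more than $|\om|^{-1}\log^2\lambda$ contribute $O(\lambda^\infty)$. Since
$W|\om|\ge c$, the number of the other images is bounded by a power of
$|\log\lambda|$. We conclude that
\begin{equation}\label{R2}
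 \|\partial_\om R_\om\|_{1\to\infty}=\|R_\om^2\|_{1\to\infty}\prec|\om|^{-1/2}.
\end{equation}

Integrate \eqref{R2} along the ray through $\om$, up to the point $\om'$ with
$|\om'|=\min(2,|\om|\log^2\lambda)$. At $\om'$, the diagonal entries on the
cylinder and on $\bZ^d$ agree up to $O(\lambda^\infty)$. Then integrate the
bound on $\bZ^d$ from $\om'$ to $0$. This gives $|R(x,x)-m|\prec|\om|^{1/2}$.
The bound on $\|R\|_{1\to2}^2=\im R(0,0)/\im\om$ in \eqref{p1} follows.

Next write $R_\om$ as a resolvent of bounded norm plus $O(|\log\lambda|)$
differences $Z=R_{\om'}-R_{2\om'}$, where $\om'=2^l\om$. Each of them satisfies
\[
 \|Z\|_{1\to\infty}\prec|\om'|^{1/2},\qquad \|Z\|_{1\to2}\prec|\om'|^{-1/2},
 \qquad \|Z\|\le C|\om'|^{-1}.
\]
By interpolation, $\|Z\|_{1\to4}\prec1$ and $\|Z\|_{6/5\to6}\prec1$. This proves
\eqref{p2}.

\subsection{The layer sums}

We have $g_k^{-2}=(E_k+\om)^2-4$. By \eqref{E}, the numbers $\pm2$ are not
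critical values of $k\mapsto E_k$. So the fraction of the momenta with
$|E_k^2-4|\le r$ is at most $C(r+1/W)$. A dyadic decomposition, together with
$W|\om|\ge c$, gives
\begin{equation}\label{g3}
 \Av_k|g_k|^3\le C|\om|^{-1/2}.
\end{equation}
In particular $|F(0)|\le\beta(0)\le C|\om|^{-1/2}$. The identity
$\im\om=(|\xi_k|^{-2}-1)\im\xi_k$ shows that
\begin{equation}\label{xi}
 \im\xi_k>0,\qquad |\xi_k|\le e^{-c|\om|}.
\end{equation}

Differentiation gives $\partial_\om\xi_k=g_k\xi_k$ and
$\partial_\om g_k=-(E_k+\om)g_k^3$. For $j\ge1$ and $x=(2j,0)$ we therefore have
\[
 R^2(0,x)=\partial_\om\Av_k\,g_k\xi_k^{2j}
 =2jF(j)-\Av_k(E_k+\om)g_k^3\xi_k^{2j}.
\]
By \eqref{R2} and \eqref{g3}, $|F(j)|\prec|\om|^{-1/2}/j$. The terms with
$j>\lambda^{-3}$ are negligible by \eqref{xi}. Summing over $j$ proves
\eqref{p3}.

Now let $|\om|\le C\lambda^2$. A positive fraction of the modes satisfies
$|E_k|\le2-c$. For these modes $|g_k|\ge c$ and $|\xi_k|\ge1-C\lambda^2$, which
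gives the first part of \eqref{p5}. For the second part, use
$\sum_j\beta(j)=\im R(0,0)/\im\om\le C\lambda^{-2}$. Then note that \eqref{xi}
implies $\sum_jj^2|\xi_k|^{2|j|}\le C\lambda^{-4}\sum_j|\xi_k|^{2|j|}$.

\subsection{The effect of the leads}

Fix a mode and abbreviate $\xi=\xi_k$, $g=g_k$ and $\xi_*=\xi(E_k)$. In this
mode, $M$ is the one-dimensional Green function with the boundary conditions
$u(0)=\xi_*u(1)$ and $u(L+1)=\xi_*u(L)$. For $j\le j'$ it equals
\[
 g\,\xi^{j'-j}\,\frac{(1+r\xi^{2(j-1)})(1+r\xi^{2(L-j')})}{1-r^2\xi^{2(L-1)}},
 \qquad r=\frac{\xi(\xi_*-\xi)}{1-\xi\xi_*}=-\frac{\om\,\xi^2\xi_*}{(1-\xi\xi_*)^2}.
\]
Both $\xi$ and $\xi_*$ lie in the closed upper half of the unit disc. Hence
\[
 |\xi-\xi_*|\le|\xi-\overline{\xi_*}|\le|1-\xi\xi_*|,\qquad
 |1-\xi^2|\le2|1-\xi\xi_*| .
\]
It follows that $|r|\le\min(1,4|\om||g|^2)$. By \eqref{xi} and \eqref{scale},
$|\xi|^{2(L-1)}\le1/2$ for small $\lambda$. So the kernel above differs from
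\eqref{mode} by at most $C|r||g||\xi|^{|j-j'|}$. Using
$\sum_j|g|^2|\xi|^{2|j|}=\im g/\im\om$, we obtain
\[
 \|M-R\|_{1\to\infty}\le C|\om|\Av_k|g_k|^3,\qquad
 \|M-R\|_{1\to2}^2\le C\Av_k|g_k|^3 .
\]
With \eqref{g3}, this proves \eqref{p4}, and hence also the bound on $M$ in
\eqref{p1}. $\;\;\Box$

\end{document}
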